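\documentclass{amsart}
\usepackage{amssymb,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\dv}{div}

\title[Potential estimates for the orthotropic $p$-Laplacian]
{Sharp gradient potential estimates for the orthotropic $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal pointwise gradient potential estimate for the
orthotropic $p$-Laplace equation with measure data, $p\ge2$, and the optimal
Lorentz condition for Lipschitz regularity. When $p>2$, both the Riesz
potential estimate and the $L(n,1)$ criterion fail.
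\end{abstract}

\maketitle

\section{Introduction}

This paper determines which data give a bounded gradient in the orthotropic
equation
\begin{equation}\label{eq}
-\dv A(Du)\equiv-\sum_{i=1}^nD_i\big(|D_iu|^{p-2}D_iu\big)=\mu .
\end{equation}
The equation is posed in an open set $\Omega\subset\R^n$, with $n\ge2$ and
$p\ge2$, and $\mu$ is a signed Radon measure. We write $f$ instead of $\mu$
when the datum is a function.

For the usual $p$-Laplacian the answer is known. Duzaar \& Mingione \cite{DM}
bounded $|Du|$ pointwise by a Wolff potential. Kuusi \& Mingione \cite{KM1}
then bounded $|Du|^{p-1}$ by the linear Riesz potential, as for the Poisson
equation. Accordingly, $f\in L(n,1)$ gives a bounded, and even continuous,
gradient \cite{CM,KM2}, in agreement with Stein's theorem \cite{S}. The same
space governs the Lipschitz regularity for wide classes of nonuniformly
elliptic problems \cite{BM}. It also appears for fully nonlinear equations,
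where Daskalopoulos, Kuusi \& Mingione \cite{DKM} reached it through a
modified Riesz potential built on $L^q$ averages of the datum.

Equation \eqref{eq} falls outside these theories, because it degenerates
whenever a single component of $Du$ vanishes, however large $|Du|$ may be.
After the early work \cite{UU}, local Lipschitz regularity for all $p\ge2$
was proved by Demengel \cite{D} for $f\in L^\infty$, and by Bousquet, Brasco,
Leone \& Verde \cite{BBLV} for $f\in W^{1,h}$ with $h>n/2$. The different
range $p\le2$ is treated in \cite{BBL}. In the plane, solutions of the
homogeneous equation are $C^1$ \cite{BB}, and a $C^{1,\alpha}$ estimate has
recently appeared in \cite{Pl}. To our knowledge, neither a gradient
potential estimate nor a borderline Lipschitz criterion has been available
for \eqref{eq} with $p>2$. We obtain both, in sharp form and in every
dimension. They involve the exponents
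\begin{equation}\label{exp}
\sigma:=\frac{(n-1)(p-2)}{p},\qquad
\kappa_q:=\frac{q}{q+\sigma}\quad (q\ge1).
\end{equation}

A \emph{weak solution} is a distributional solution in
$W^{1,p}_{\rm loc}(\Omega)$. For general measures we use solutions obtained
as limits of approximations, as in \cite{BG}. We call $u$ a \emph{SOLA} if
on every ball $B\Subset\Omega$ it is the $W^{1,1}(B)$-limit of weak solutions
with bounded data $f_m\rightharpoonup\mu$ such that
$\limsup_m\int_{B'}|f_m|\,dx\le|\mu|(\overline{B'})$ for all balls
$B'\subset B$.

\begin{theorem}[Lorentz space regularity]\label{lorentz}
Let $u$ be a weak solution to \eqref{eq} with
$$
f\in L(n,\kappa_n),\qquad \kappa_n=\frac{np}{np+(n-1)(p-2)} .
$$
Then $u$ is locally Lipschitz continuous. For every ball $B_r\Subset\Omega$,
$$
\|Du\|_{L^\infty(B_{r/2})}^{p-1}\le c\,\|f\|_{L(n,\kappa_n)(B_r)}
+c\left(\fint_{B_r}|Du|\,dx\right)^{p-1},
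$$
where $c\equiv c(n,p)$.
\end{theorem}

In particular, $f\in L^q$ with $q>n$ is sufficient. To state the pointwise
estimate we introduce, for $q\ge1$ and $0<\kappa\le1$, the potentials
$$
\bP^f_{q,\kappa}(x,r):=\left(\int_0^r
\left[\varrho\left(\fint_{B_\varrho(x)}|f|^q\,dy\right)^{1/q}\right]^{\kappa}
\frac{d\varrho}{\varrho}\right)^{1/\kappa}.
$$
For $q=1$ they make sense for measures, with
$|\mu|(B_\varrho(x))/|B_\varrho|$ in place of the average. The truncated
Riesz potential corresponds to $q=\kappa=1$, and the modified Riesz potential
of \cite{DKM} to $\kappa=1$. The Wolff potential of \cite{DM}, raised to the
power $p-1$, corresponds to $q=1$ and $\kappa=1/(p-1)$.

\begin{theorem}[Gradient potential estimate]\label{pot}
Let $u$ be a weak solution or a SOLA to \eqref{eq}. If $x_0$ is a Lebesgue
point of $Du$ and $B_r(x_0)\subset\Omega$, then
\begin{equation}\label{est}
|Du(x_0)|^{p-1}\le c\,\bP^\mu_{q,\kappa_q}(x_0,r)
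+c\left(\fint_{B_r(x_0)}|Du|\,dx\right)^{p-1}
\end{equation}
holds with $q=1$. If $u$ is a weak solution and $\mu\in L^q_{\rm loc}$ for
some $1<q<\infty$, then \eqref{est} also holds with this $q$. The constant
$c$ depends only on $n,p,q$.
\end{theorem}

For $p=2$ we have $\kappa_q=1$, and the classical results are recovered. For
$p>2$ the exponents are smaller than one, and they cannot be increased.

\begin{theorem}[Optimality]\label{sharp}
Let $p>2$.
\begin{itemize}
\item[(i)] There is a weak solution to \eqref{eq} in $B_1$ whose gradient is
unbounded near the origin, although $f\in L(n,\gamma)$ for every
$\gamma>\kappa_n$.
\item[(ii)] Let $1\le q<n$ and $\kappa_q<\kappa\le1$. With
$\bP_{q,\kappa}$ in place of $\bP_{q,\kappa_q}$, estimate \eqref{est} is
false for every constant $c$, even among weak solutions with bounded data.
\end{itemize}
\end{theorem}

Thus the $L(n,1)$ criterion and the Riesz potential estimate fail for every
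$p>2$ and every $n\ge2$. For $p>2$ the Wolff potential estimate holds exactly
when $\kappa_1\ge1/(p-1)$, that is, when $p\ge n-1$. This loss is visible
only in the borderline case. Below it, the integrability of the gradient is
the same as for the $p$-Laplacian.

\begin{theorem}\label{cz}
Let $u$ be a weak solution or a SOLA to \eqref{eq}. For $1<q<n$ and
$0<\gamma\le\infty$, the implication
$$
f\in L(q,\gamma)\ \Longrightarrow\ |Du|^{p-1}\in L\big(nq/(n-q),\gamma\big)
$$
holds locally in $\Omega$.
\end{theorem}

We do not address the continuity of $Du$ or the range $p<2$.

The plan of the proof comes from \cite{DKM}. One looks for the quantity that
correctly measures the datum at a single scale, proves a one-step estimate,
and adds these estimates along a geometric sequence of balls. The resulting
series is a modified potential, from which Lorentz conditions can be read
off. In \cite{DKM} the one-step estimate is an excess decay, inherited from
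$C^{1,\alpha}$ theory. We use no such theory. We show instead that a bound on
the partial derivatives passes from one scale to the next with
\emph{multiplicative constant one} and an additive error
(Lemma \ref{stab}). Gradient potential estimates in the absence of $C^1$
regularity have also been found recently for Hessian equations \cite{H,LMZ}.

The error has a geometric explanation. Near the slope $e_1$, a perturbation
that raises $D_1u$ by $d$ can stay inside a tube of length one and width
$d^{(p-2)/p}$. The tube has volume $d^\sigma$, and a mass $d^{1+\sigma}$ is
enough to sustain the perturbation. Lemma \ref{dg} is a De Giorgi type
statement with exactly this scaling.

The use of De Giorgi's method with fractional Sobolev spaces for gradient
potential estimates goes back to Mingione \cite{M}. The integration by parts
in \eqref{identity} is in the spirit of the mixed Caccioppoli inequalities of
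\cite{BBLV}, and the gain of half a derivative that follows is a simple
relative of the estimates for kinetic equations in \cite{Bo}. To reach
measure data with the right exponent, we also localize the iteration in the
\emph{values} of the difference of two solutions.

Section \ref{prel} contains the one-step estimate. In Section \ref{proofs}
we sum it, deduce Theorems \ref{pot}, \ref{lorentz} and \ref{cz}, and
construct the examples for Theorem \ref{sharp}. The letter $c$ denotes a
positive constant that may change from line to line and depends only on $n$,
$p$ and the parameters indicated. Balls are centered at the origin when no
center is specified, and $x=(x_1,x')\in\R\times\R^{n-1}$.

\section{Preliminaries}\label{prel}

\subsection{Regular solutions and comparison estimates}
For $\eps,s\in(0,1]$ we set
\begin{equation}\label{reg}
\cA(\xi):=A(\xi)+\eps(s^2+|\xi|^2)^{(p-2)/2}\xi .
\end{equation}
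A \emph{regular solution} is a weak solution to $-\dv\cA(Dg)=f$ with bounded
$f$. The field $\cA$ is of class $C^1$ and satisfies the standard
nondegenerate growth and ellipticity conditions of order $p$, with constants
depending on $\eps$ and $s$. Hence regular solutions belong to
$C^1\cap W^{2,2}_{\rm loc}$; see \cite{T}. We use this fact only
qualitatively, and all constants below are independent of $\eps$ and $s$.

The matrix $D\cA(\xi)$ is symmetric and satisfies
\begin{equation}\label{ell}
\sum_{i=1}^n|\xi_i|^{p-2}\eta_i^2\le D\cA(\xi)\eta\cdot\eta
\le c(1+|\xi|)^{p-2}|\eta|^2 .
\end{equation}
Moreover,
\begin{equation}\label{mono}
D\cA(\xi)(\xi-\eta)\cdot(\xi-\eta)+|\xi-\eta|^p
\le c\,\big(\cA(\xi)-\cA(\eta)\big)\cdot(\xi-\eta).
\end{equation}
This follows by integrating $D\cA$ along the segment from $\eta$ to $\xi$,
since $\int_0^1|b+t(a-b)|^{p-2}dt\ge c^{-1}(|a|+|b|)^{p-2}$ for scalars or
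vectors $a,b$.

We measure the distance between $g,h\in W^{1,p}(B)$ by the \emph{flux}
$$
\cF(g,h;B):=\sup_I\frac1{|I|}\int_{B\cap\{g-h\in I\}}
\big(\cA(Dg)-\cA(Dh)\big)\cdot(Dg-Dh)\,dx ,
$$
where $I$ runs over the bounded nontrivial intervals of $\R$. The flux is
symmetric in $g,h$ and increases with $B$.

\begin{remark}[Scaling]\label{scaling}
If $g$ is a regular solution in $B_r(y)$, then $g(y+rx)/r$ is a regular
solution in $B_1$, with the same field and datum $rf(y+rx)$. Rescaling two
functions in this way multiplies their flux by $r^{1-n}$. Dividing $g$ by
$\lambda\ge s$ replaces $f$ by $f/\lambda^{p-1}$ and $s$ by $s/\lambda$.
Finally, the class of regular solutions is invariant under permutations and
reflections of the coordinates.
\end{remark}

The next lemma is the truncation argument of Boccardo \& Gallou\"et \cite{BG}.

\begin{lemma}\label{comp}
If $g,h$ are regular solutions in a ball $B$, with data $f_g,f_h$ and
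$g-h\in W^{1,p}_0(B)$, then
\begin{equation}\label{flux}
\cF(g,h;B)\le\|f_g-f_h\|_{L^1(B)} .
\end{equation}
For arbitrary $g,h\in W^{1,p}(B_r)$ we have
\begin{equation}\label{L1}
\fint_{B_r}|Dg-Dh|\,dx\le c\,\big[r^{1-n}\cF(g,h;B_r)\big]^{1/(p-1)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=g-h$. Testing the difference of the equations with
$\int_0^z1_I(t)\,dt$, which is bounded by $|I|$, gives \eqref{flux}.

For \eqref{L1}, take $r=1$ and assume $0<\cF<\infty$, the other cases being
trivial. Divide $z$ by $\cF^{1/(p-1)}$ and subtract its average. By
\eqref{mono}, the new function satisfies
$\int_{\{z\in I\}}|Dz|^p\,dx\le c|I|$ for all $I$. Summing over unit
intervals, we get $\int_{B_1}|Dz|^p(1+|z|)^{-b}\,dx\le c$ with $b=1+1/(2n)$.
Since $b/(p-1)\le n/(n-1)$, the H\"older and Sobolev--Poincar\'e
inequalities give
$$
\int_{B_1}|Dz|\,dx\le c\left(\int_{B_1}(1+|z|)^{\frac b{p-1}}dx\right)^{\frac{p-1}p}
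\le c\left(1+\int_{B_1}|Dz|\,dx\right)^{b/p}.
$$
As $b<p$, the left-hand side is bounded by a constant.
\end{proof}

\subsection{A De Giorgi type lemma}
In the following statement the auxiliary function $z$ will be either zero or
the difference of two solutions. Smallness is required only in each layer
$\{z\in I\}$, and no bound on the number of layers is assumed.

\begin{lemma}\label{dg}
For every $\Lambda\ge1$ there is $\eps_0\equiv\eps_0(n,p,\Lambda)>0$ with the
following property. Let $g$ be a regular solution in $B_1$, let $k\ge1/2$
and $0<d\le\Lambda$, and assume that
$$
|Dg|\le\Lambda,\qquad D_1g\le k+2d,\qquad |f|\le d\qquad\text{in }B_1 .
$$
Put $\bA=D\cA(Dg)$. Assume also that some $z\in C^1(B_1)$ satisfies
\begin{align}
\int_{B_1\cap\{z\in I\}}\big(\bA Dz\cdot Dz+|Dz|^p\big)\,dx
&\le\eps_0d^{\sigma+1}|I|,\label{H1}\\
\big|B_1\cap\{z\in I\}\cap\{D_1g>k\}\big|&\le\eps_0d^{\sigma-1}|I|\label{H2}
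\end{align}
for every interval $I$ with $|I|\ge d$. Then $D_1g\le k+d$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\Lambda$. Set
$$
\delta=d^{(p-2)/p},\qquad \tau=d^{2/p},
$$
so that
\begin{equation}\label{rel}
\delta\tau=d,\qquad \tau^{p-2}=\delta^2,\qquad \delta^{n-1}=d^\sigma,
\qquad\delta\le c .
\end{equation}
With $R=64^n$ and $j\ge0$, define
$$
k_j=k+(1-2^{-j})d,\quad \rho_j=\tfrac12+2^{-j-1},\quad \ell_j=R^jd,
\quad X_j=\eps_0R^{-j},
$$
and
$$
Y_j=d^{-\sigma}\sup_{|I|=\ell_j}
\big|B_{\rho_j}\cap\{z\in I\}\cap\{D_1g>k_j\}\big| .
$$
We prove by induction that $Y_j\le X_j$. This implies the lemma, because
$X_j\to0$, $\ell_j\to\infty$, $z$ is bounded in $B_{1/2}$ and $Dg$ is
continuous. The case $j=0$ is \eqref{H2}.

Assume $Y_j\le X_j$. Fix an interval $I$ of length $\ell_j$ and put
$$
E=B_{\rho_j}\cap\{z\in I\}\cap\{D_1g>k_j\},\qquad\text{so that}\quad
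|E|\le d^\sigma X_j .
$$

\emph{Step 1: Energy estimate.}
Choose $\eta\in C_0^\infty(B_{\rho_j})$ equal to one on $B_{\rho_{j+1}}$,
with $0\le\eta\le1$ and $|D\eta|\le c2^j$. Choose $\psi\in C_0^\infty(I)$
equal to one on the middle third of $I$, with $0\le\psi\le1$ and
$|\psi'|\le c/\ell_j$. Let $\zeta=\eta\,\psi(z)$. By \eqref{ell} and
\eqref{H1},
\begin{equation}\label{cut1}
\int_E\bA D\zeta\cdot D\zeta\,dx
\le c4^j|E|+c\,\ell_j^{-1}\eps_0d^{\sigma+1}\le c4^jd^\sigma X_j .
\end{equation}
From $|Dz|^2\le\tau^2+\tau^{2-p}|Dz|^p$ and \eqref{rel} we get
$\delta^2|Dz|^2\le d^2+|Dz|^p$. Therefore we also have
\begin{equation}\label{cut2}
\delta^2\int_E|D\zeta|^2dx\le c4^j|E|
+c\,\ell_j^{-2}\big(d^2|E|+\eps_0d^{\sigma+1}\ell_j\big)\le c4^jd^\sigma X_j .
\end{equation}

Differentiating the equation gives
$$
\int\bA\,DD_1g\cdot D\varphi\,dx=-\int fD_1\varphi\,dx
$$
for compactly supported $\varphi\in W^{1,2}(B_1)$. We take
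$\varphi=w\zeta^2$, where $w=(D_1g-k_j)_+\le2d$. Since $D_1g>1/2$ on $E$,
\eqref{ell} yields
\begin{equation}\label{one}
\xi_1^2\le c\,\bA\xi\cdot\xi\qquad\text{on }E,\ \text{for all }\xi\in\R^n .
\end{equation}
Young's inequality, \eqref{one} and \eqref{cut1} now give
\begin{equation}\label{cacc}
\int_E\zeta^2\bA\,DD_1g\cdot DD_1g\,dx
\le c\int_E\big(w^2\bA D\zeta\cdot D\zeta+f^2\big)\,dx
\le c4^jd^{\sigma+2}X_j .
\end{equation}

\emph{Step 2: The degenerate directions.}
Take a smooth $\phi\colon\R\to[0,1]$ that vanishes on $(-\infty,k_j]$ and
equals one on $[k_{j+1},\infty)$, with $|\phi'|\le c2^j/d$ and
$|\phi''|\le c4^j/d^2$. Below, $\phi$ and its derivatives are evaluated at
$D_1g$. Let $\Phi=\zeta\phi$, extended by zero to $\R^n$. It vanishes outside
$E$. By \eqref{cut1}, \eqref{one} and \eqref{cacc},
\begin{equation}\label{phi1}
\|\Phi\|_{L^2}^2+\|D_1\Phi\|_{L^2}^2\le c16^jd^\sigma X_j .
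\end{equation}

For $i\ge2$, estimate \eqref{cacc} gives no useful control of $D_{1i}g$
where $D_ig$ is small. On that set we read $D_{1i}g$ as the $x_1$-derivative
of a small function. Let $\beta_i=\max\{-\tau,\min\{D_ig,\tau\}\}$. Then
$D_{1i}g=1_{\{|D_ig|>\tau\}}D_{1i}g+D_1\beta_i$ almost everywhere. It follows
that
\begin{equation}\label{identity}
\delta D_i\Phi=P_i+D_1Q_i,
\end{equation}
where $Q_i=\delta\zeta\phi'\beta_i$ and
$$
P_i=\delta\phi D_i\zeta+\delta\zeta\phi'1_{\{|D_ig|>\tau\}}D_{1i}g
-\delta\beta_i\big(\phi'D_1\zeta+\zeta\phi''D_{11}g\big).
$$
All these terms vanish outside $E$. By \eqref{rel},
$$
\delta|\beta_i|\le d,\qquad
\delta^21_{\{|D_ig|>\tau\}}\le|D_ig|^{p-2}.
$$
In particular $|Q_i|\le c2^j1_E$. The first term of $P_i$ is estimated by
\eqref{cut2}, the second by \eqref{ell} and \eqref{cacc}, and the third by
\eqref{cut1}, \eqref{one} and \eqref{cacc}. Altogether,
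\begin{equation}\label{PQ}
\|P_i\|_{L^2}^2+\|Q_i\|_{L^2}^2\le c64^jd^\sigma X_j .
\end{equation}

\emph{Step 3: Gain of integrability.}
We pass to the variables $y=(x_1,x'/\delta)$ and keep the names of the
functions. Integrals are divided by $\delta^{n-1}=d^\sigma$, and
\eqref{identity} becomes $\partial_{y_i}\Phi=P_i+\partial_{y_1}Q_i$. Taking
the Fourier transform and multiplying by $|\widehat\Phi|$, we find
$$
|\xi_i||\widehat\Phi|^2\le|\widehat P_i||\widehat\Phi|
+|\widehat Q_i||\xi_1\widehat\Phi|\qquad(i\ge2).
$$
Also $|\xi_1||\widehat\Phi|^2=|\widehat\Phi||\xi_1\widehat\Phi|$. Hence
\eqref{phi1}, \eqref{PQ} and the embedding of $\dot H^{1/2}(\R^n)$ into
$L^{2n/(n-1)}(\R^n)$ give
$$
\left(\int|\Phi|^{\frac{2n}{n-1}}dy\right)^{\frac{n-1}n}
\le c\int|\xi||\widehat\Phi|^2d\xi\le c64^jX_j .
$$
We have $\Phi=1$ at the points of $B_{\rho_{j+1}}$ where $D_1g>k_{j+1}$ and
$z$ lies in the middle third of $I$. Any interval of length $\ell_{j+1}$ is
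covered by $3R$ such middle thirds. Recalling that $R=64^n$, we obtain
$$
Y_{j+1}\le3R\,(c64^jX_j)^{\frac n{n-1}}\le c\,\eps_0^{\frac1{n-1}}X_{j+1},
$$
with $c$ independent of $j$. A small choice of $\eps_0$ closes the induction.
\end{proof}

\subsection{Lipschitz bounds and their stability}
We shall use twice the standard iteration lemma \cite[Lemma 6.1]{Gi}. It
states that if $S\ge0$ is bounded on $[a,b]$ and
\begin{equation}\label{iter}
S(\rho)\le\tfrac34S(\rho')+K(\rho'-\rho)^{-m}\qquad
\text{for }a\le\rho<\rho'\le b,
\end{equation}
with $K\ge0$ and $m>0$, then $S(a)\le c(m)K(b-a)^{-m}$.

The first consequence of Lemma \ref{dg} is a version of the Lipschitz
estimates of \cite{BBLV,D}. We include the proof because we need uniformity
in $\eps$ and $s$.

\begin{lemma}\label{lip}
If $g$ is a regular solution in $B_1$, then
$$
\sup_{B_{1/2}}|Dg|\le cK,\qquad\text{where}\quad
K:=s+\int_{B_1}|Dg|\,dx+\|f\|_{L^\infty(B_1)}^{1/(p-1)} .
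$$
\end{lemma}

\begin{proof}
Let $S(\rho)=\max_i\sup_{B_\rho}|D_ig|$. Fix $1/2\le\rho<\rho'\le3/4$ and
put $t=\rho'-\rho$, $M=S(\rho')$. Suppose that $M\ge c_1t^{-n}K$, with
$c_1\equiv c_1(n,p)$ large. For $y\in B_\rho$, the function $g(y+tx)/(tM)$
satisfies the assumptions of Lemma \ref{dg} with $\Lambda=\sqrt n$, $k=1/2$,
$d=1/4$ and $z=0$; here \eqref{H2} follows from Chebyshev's inequality. Thus
$D_1g(y)\le3M/4$. By symmetry the same holds for all $\pm D_ig(y)$. In either
case $S(\rho)\le\frac34S(\rho')+c_1t^{-n}K$, and the iteration lemma applies.
\end{proof}

The next lemma is the one-step estimate. It is essential that $k$ appears in
the conclusion with coefficient one.

\begin{lemma}\label{stab}
Let $g$ be a regular solution in $B_1$, and let $h\in C^1(B_1)$ satisfy
$\max_i|D_ih|\le k$ in $B_1$, where $1\le k\le2$. Assume that for some
$\omega\in[0,1]$
$$
\|f\|_{L^\infty(B_1)}\le\omega,\qquad \cF(g,h;B_1)\le\omega^{1+\sigma}.
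$$
Then $\max_i|D_ig|\le k+c\,\omega$ in $B_{1/4}$, with $c\equiv c(n,p)$.
\end{lemma}

\begin{proof}
By \eqref{L1} and Lemma \ref{lip}, $|Dg|\le\Lambda\equiv\Lambda(n,p)$ in
$B_{1/2}$. By symmetry it is enough to estimate
$S(\rho)=\sup_{B_\rho}(D_1g-k)_+$. Fix $1/4\le\rho<\rho'\le1/2$ and put
$t=\rho'-\rho$, $d=S(\rho')/4$. Suppose that
\begin{equation}\label{large}
d>c_1t^{1-n}\omega ,
\end{equation}
with $c_1\equiv c_1(n,p)\ge1$ to be chosen. For $y\in B_\rho$, rescale $g$
and $h$ from $B_t(y)$ to $B_1$ as in Remark \ref{scaling}. We keep their
names and let $z=g-h$. Then $|f|\le d$ and $D_1g\le(k+2d)+2d$. Moreover,
\eqref{mono} gives, for every interval $I$,
$$
\int_{B_1\cap\{z\in I\}}\big(\bA Dz\cdot Dz+|Dz|^p\big)\,dx
\le c\,t^{1-n}\omega^{1+\sigma}|I|\le\frac c{c_1}\,d^{1+\sigma}|I| .
$$
On the set $\{D_1g>k+2d\}$ we have $D_1g\ge1$ and $D_1z\ge2d$. Hence
$\bA Dz\cdot Dz\ge4d^2$ there, by \eqref{ell}. For $c_1$ large, both
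\eqref{H1} and \eqref{H2} therefore hold, with $k+2d$ in place of $k$. Lemma
\ref{dg} gives $D_1g(y)\le k+3d$ in the original variables.

Whether or not \eqref{large} holds, we conclude that
$S(\rho)\le\frac34S(\rho')+4c_1t^{1-n}\omega$. The iteration lemma gives
$S(1/4)\le c\,\omega$.
\end{proof}

\subsection{Lorentz spaces}
For $1\le q<\infty$ and $0<\gamma<\infty$ we use the quasinorm
$$
\|f\|_{L(q,\gamma)(B)}^\gamma:=\int_0^\infty
\Big(t\,\big|\{x\in B:|f(x)|>t\}\big|^{1/q}\Big)^\gamma\frac{dt}t ,
$$
with the usual supremum when $\gamma=\infty$. These spaces increase with
$\gamma$, and $L(q,q)=L^q$. The $L(n,\gamma)$ quasinorm of the datum is
invariant under the dilation in Remark \ref{scaling}. We refer to
\cite[Section 1.4]{Gr} for further properties.

\section{Proof of results}\label{proofs}

All the positive results come from the following summation lemma. At each
scale the datum may be split freely into a bounded part and a part of small
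mass. We write $r_j=4^{-j}$.

\begin{lemma}\label{sum}
There are $\eps_1>0$ and $c$, depending only on $n,p$, with the following
property. Let $u\in W^{1,p}(B_2)$ be a weak solution to \eqref{eq} and let
$J\ge0$. Suppose that, for $0\le j\le J$, we have $\mu=f_j+\mu_j$ in
$B_{2r_j}$ with
\begin{equation}\label{split}
r_j\|f_j\|_{L^\infty(B_{2r_j})}\le\omega_j,\qquad
r_j^{1-n}|\mu_j|(B_{2r_j})\le\omega_j^{1+\sigma}.
\end{equation}
Then
$$
\fint_{B_1}|Du|\,dx+\sum_{j=0}^J\omega_j\le\eps_1
\quad\Longrightarrow\quad \fint_{B_{r_{J+1}}}|Du|\,dx\le c .
$$
\end{lemma}

\begin{proof}
Let $0<\eps<r_J$ and take $s=\eps$ in \eqref{reg}. A superscript $\eps$
denotes mollification at scale $\eps$. Let $v\in u+W^{1,p}_0(B_1)$ solve
$-\dv\cA(Dv)=\mu^\eps$. Since $\mu^\eps=-\dv[A(Du)]^\eps$, testing with $v-u$
and using \eqref{mono} gives
$$
\|Dv-Du\|_{L^p(B_1)}^{p-1}\le c\,
\big\|[A(Du)]^\eps-\cA(Du)\big\|_{L^{p/(p-1)}(B_1)}\longrightarrow0
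\qquad\text{as }\eps\to0 .
$$
It is therefore enough to prove the conclusion for $v$. We may assume that
$\eps\le\eps_1$ and $\fint_{B_1}|Dv|\,dx\le2\eps_1$.

For $0\le j\le J$, let $h_j\in u+W^{1,p}_0(B_1)$ be the regular solution to
$$
-\dv\cA(Dh_j)=\mu^\eps-\mu_j^\eps1_{B_{r_j}}\qquad\text{in }B_1 .
$$
In $B_{r_j}$ its datum is $f_j^\eps$, which is bounded by $\omega_j/r_j$. By
\eqref{flux} and \eqref{split},
\begin{align}
\cF(v,h_j;B_1)&\le r_j^{n-1}\omega_j^{1+\sigma},\label{f1}\\
\cF(h_{j+1},h_j;B_1)&\le r_j^{n-1}\omega_j^{1+\sigma}
+r_{j+1}^{n-1}\omega_{j+1}^{1+\sigma}\qquad(j<J).\label{f2}
\end{align}
We claim that, if $c_2\equiv c_2(n,p)$ is large and $\eps_1$ is then chosen
small,
\begin{equation}\label{claim}
\max_i\sup_{B_{r_{j+1}}}|D_ih_j|\le k_j:=1+c_2\sum_{l=0}^{j-1}
(\omega_l+\omega_{l+1})\le2 .
\end{equation}
The last inequality holds as soon as $2c_2\eps_1\le1$. For $j=0$, the first
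one follows from \eqref{f1}, \eqref{L1} and Lemma \ref{lip} when $\eps_1$ is
small. Assume it holds for some $j<J$. Rescale $B_{r_{j+1}}$ to $B_1$ and
apply Lemma \ref{stab} with $g=h_{j+1}$, $h=h_j$ and $k=k_j$. By \eqref{f2}
we may take $\omega=4^{n-1}(\omega_j+\omega_{j+1})$, which is at most one.
This gives \eqref{claim} for $j+1$.

Finally, \eqref{claim} with $j=J$, \eqref{f1} and \eqref{L1} imply
$$
\fint_{B_{r_{J+1}}}|Dv|\,dx\le2\sqrt n+c\,\omega_J^{(1+\sigma)/(p-1)}\le c .
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
By scaling we take $x_0=0$ and $r=4$, and we assume that the right-hand side
of \eqref{est} is finite. Dividing $u$ by $\lambda>0$ divides the datum, and
hence its potential, by $\lambda^{p-1}$. It is therefore enough to prove
$|Du(0)|\le c$ when $\bP^\mu_{q,\kappa_q}(0,4)$ and $\fint_{B_4}|Du|\,dx$ are
smaller than a constant depending on $n,p,q$.

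For $q=1$ we take $f_j=0$ and
$$
\omega_j=\big(r_j^{1-n}|\mu|(\overline{B_{2r_j}})\big)^{1/(1+\sigma)} .
$$
For $q>1$ and $\mu=f$ we set
$$
\omega_j=\left(r_j^{q-n}\int_{B_{2r_j}}|f|^q\,dx\right)^{1/(q+\sigma)},
\qquad f_j=f\,1_{\{|f|\le\omega_j/r_j\}} .
$$
Then \eqref{split} holds. For $q>1$ this is trivial if $\omega_j=0$, and
otherwise it follows from
$$
r_j^{1-n}\int_{B_{2r_j}}|f-f_j|\,dx
\le r_j^{1-n}\Big(\frac{\omega_j}{r_j}\Big)^{1-q}\int_{B_{2r_j}}|f|^q\,dx
=\omega_j^{1+\sigma}.
$$
In both cases, $\omega_j$ is bounded by a constant times the part of the
integral defining $[\bP^\mu_{q,\kappa_q}(0,4)]^{\kappa_q}$ over
$2r_j<\varrho<4r_j$. Hence
$$
\sum_{j=0}^\infty\omega_j\le c\,\big[\bP^\mu_{q,\kappa_q}(0,4)\big]^{\kappa_q}.
$$
We may thus assume that
$\fint_{B_1}|Du|\,dx+\sum_j\omega_j\le\eps_1/2$.

If $u$ is a weak solution, Lemma \ref{sum} gives
$\fint_{B_{r_{J+1}}}|Du|\,dx\le c$ for every $J$. If $u$ is a SOLA and $q=1$,
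fix $J$. Only finitely many balls are involved, so the lemma applies to all
sufficiently late terms of an approximating sequence on $B_3$. The same bound
follows in the limit. Letting $J\to\infty$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lorentz}]
Write $\theta=\kappa_n$. Let $x_0\in B_{r/2}$ be a Lebesgue point of $Du$,
and rescale $B_{r/2}(x_0)$ to $B_2$. By homogeneity and Lemma \ref{sum}, it
is enough to find splittings \eqref{split} such that
\begin{equation}\label{goal}
\sum_{j=0}^\infty\omega_j\le c\,\|f\|_{L(n,\theta)(B_2)}^\theta .
\end{equation}
For $m\in\mathbb Z$ put
$$
E_m=\{x\in B_2:2^m<|f(x)|\le2^{m+1}\},\qquad
a_m=2^m|E_m|^{1/n},\qquad s_m=2^{-m}a_m^\theta ,
$$
and disregard the indices with $|E_m|=0$. Then
$\sum_ma_m^\theta\le c\|f\|^\theta_{L(n,\theta)(B_2)}$.

We treat $f1_{E_m}$ as a bounded function at scales below $s_m$, and as a
measure at scales above it. That is, we take
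$f_j=\sum_{s_m\ge r_j}f1_{E_m}$. Since $t\mapsto t^{1/(1+\sigma)}$ is
subadditive, \eqref{split} holds with
$$
\omega_j=\sum_{m:\,s_m\ge r_j}2^{m+1}r_j
+\sum_{m:\,s_m<r_j}\big(2^{m+1}|E_m|\,r_j^{1-n}\big)^{1/(1+\sigma)} .
$$
For fixed $m$, both sums over $j$ are geometric. Therefore
$$
\sum_j\omega_j\le c\sum_m\Big[2^ms_m
+\big(2^m|E_m|\,s_m^{1-n}\big)^{1/(1+\sigma)}\Big].
$$
Now $2^ms_m=a_m^\theta$. Since $n=\theta(n+\sigma)$, we also have
$$
2^m|E_m|\,s_m^{1-n}=a_m^{n-\theta(n-1)}=a_m^{\theta(1+\sigma)} .
$$
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cz}]
The statement is local, so we may cut off $f$ and regard it as a function on
$\R^n$. Let $Mf$ be its Hardy--Littlewood maximal function. For $1<t<n$,
$$
\varrho\fint_{B_\varrho(x)}|f|\,dy\le
\min\big\{\varrho\,Mf(x),\ c\,\varrho^{1-n/t}\|f\|_{L^t}\big\}.
$$
We split the integral defining the potential at the radius where the two
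bounds agree, as in Hedberg's classical argument. This gives
$$
\bP^f_{1,\kappa_1}(x,r)\le c\,[Mf(x)]^{1-t/n}\|f\|_{L^t}^{t/n}.
$$
Hence the quasilinear operator $f\mapsto\bP^f_{1,\kappa_1}(\cdot,r)$ is
bounded from $L^t$ to $L^{nt/(n-t)}$ for every $1<t<n$. By the off-diagonal
Marcinkiewicz theorem \cite[Theorem 1.4.19]{Gr}, it is bounded from
$L(q,\gamma)$ to $L(nq/(n-q),\gamma)$. It remains to apply \eqref{est} for
measure data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We stack the tubes described in the Introduction and place the datum at their
far ends.

\emph{Step 1: A subsolution in the half ball.}
Write $\Delta'v=\sum_{i\ge2}D_i(|D_iv|^{p-2}D_iv)$. Take
$\chi_0\in C_0^\infty(\{|x'|<1\})$ with $0\le\chi_0\le1$ and $\chi_0=1$ for
$|x'|\le1/2$. Let $\chi=\chi_0^m$, where $m\ge3$ is an integer with
$(m-1)(p-2)\ge2$. Then
$$
|\Delta'\chi|\le c\,\chi_0^{(m-1)(p-2)+m-2}\le c\,\chi .
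$$
Let $\vartheta\ge0$ be smooth on $[0,\infty)$ and supported in $[0,1)$, with
$\vartheta(t)=t+t^2$ for $t\le1/2$. For $j\ge2$ define
$$
d_j=1/j,\qquad\delta_j=d_j^{(p-2)/p},\qquad s_2=1/4,\qquad
s_{j+1}=\delta_js_j/4,
$$
and the tubes
$$
T_j=\{0<x_1<s_j,\ |x'|<\delta_js_j\},\qquad T_j^+=T_j\cap\{x_1>s_j/2\}.
$$
With $b\in(0,1)$ to be chosen, put
$$
v_j(x)=b\,d_js_j\,\vartheta\Big(\frac{x_1}{s_j}\Big)\,
\chi\Big(\frac{x'}{\delta_js_j}\Big),\qquad
w_J=x_1+\sum_{j=2}^Jv_j\qquad(x_1\ge0).
$$
Since $d_j^{p-1}\delta_j^{-p}=d_j$, we have
$|\Delta'v_j|\le c\,b^{p-1}d_j\chi/s_j$, where $\chi$ is evaluated at
$x'/(\delta_js_j)$.

On $T_j$, the earlier terms add up to a function of $x_1$ alone:
$$
x_1+\sum_{2\le i<j}v_i=U_j(x_1):=x_1+b\sum_{2\le i<j}d_i
\Big(x_1+\frac{x_1^2}{s_i}\Big).
$$
There it satisfies $U_j''\ge0$ and $1\le U_j'\le c\log j$. Consequently
$$
\dv A\big(D(U_j+v_j)\big)\ge(p-1)|U_j'+D_1v_j|^{p-2}D_{11}v_j+\Delta'v_j
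\qquad\text{in }T_j .
$$
In $T_j\setminus T_j^+$ we have $D_1v_j\ge0$ and $D_{11}v_j=2bd_j\chi/s_j$.
So the right-hand side is at least $(2b-cb^{p-1})d_j\chi/s_j$. As $p>2$, we
can fix $b$ so small that this is nonnegative. In $T_j^+$, the right-hand
side is at least $-t_j$, where
$$
t_j:=c\,(\log j)^{p-2}d_j/s_j .
$$
At each point we use the last tube $T_j$ with $j\le J$ that contains it;
outside $T_2$ the function $w_J$ is affine. This shows that
\begin{equation}\label{sub}
-\dv A(Dw_J)\le F_J:=\sum_{j=2}^Jt_j1_{T_j^+}\qquad\text{in }
B_1^+:=B_1\cap\{x_1>0\}.
\end{equation}
Moreover, $w_J=x_1$ on $\partial B_1^+$.

\emph{Step 2: Size of the data.}
We extend $F_J$, $2\le J\le\infty$, to $B_1$ as an odd function of $x_1$. The
sets $T_j^+$ are disjoint and $|T_j^+|\le c\,s_j^nd_j^\sigma$. If
$\kappa_n<\gamma\le1$, the subadditivity of $t\mapsto t^{\gamma/n}$ gives
\begin{equation}\label{size1}
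\|F_\infty\|_{L(n,\gamma)}^\gamma\le c\sum_j\big(t_j|T_j^+|^{1/n}\big)^\gamma
\le c\sum_j(\log j)^{\gamma(p-2)}j^{-\gamma/\kappa_n}<\infty .
\end{equation}
Now let $1\le q<n$ and $\kappa_q<\kappa\le1$. The set $T_j^+$ does not meet
$B_\varrho$ when $\varrho\le s_j/2$. Therefore, uniformly in $J$,
\begin{equation}\label{size2}
\begin{split}
\big[\bP^{F_J}_{q,\kappa}(0,1/2)\big]^\kappa
&\le c\sum_j\int_{s_j/2}^\infty
\big(t_j|T_j^+|^{1/q}\varrho^{1-n/q}\big)^\kappa\frac{d\varrho}\varrho\\
&\le c\sum_j(\log j)^{\kappa(p-2)}j^{-\kappa/\kappa_q}<\infty .
\end{split}
\end{equation}

\emph{Step 3: Conclusion.}
By \eqref{size1}, the functions $F_J$ are bounded in $L^n(B_1)$, and hence in
the dual of $W^{1,p}_0(B_1)$. Let $u_J\in x_1+W^{1,p}_0(B_1)$ solve
\eqref{eq} with datum $F_J$, for $2\le J\le\infty$. These solutions are
bounded in $W^{1,p}(B_1)$. By uniqueness they are odd in $x_1$, so their
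trace on $\{x_1=0\}$ is zero. For finite $J$, \eqref{sub} and the comparison
principle in $B_1^+$ give $u_J\ge w_J$ and $u_\infty\ge w_J$. Near the origin
in $B_1^+$ we have
$$
w_J\ge\lambda_Jx_1,\qquad\text{where}\quad
\lambda_J:=1+b\sum_{j=2}^J\frac1j\longrightarrow\infty .
$$
Thus, in every neighborhood of the origin, the essential suprema of $|Du_J|$
and $|Du_\infty|$ are at least $\lambda_J$. Together with \eqref{size1}, this
proves (i) with $u=u_\infty$.

For finite $J$ the datum $F_J$ is bounded, so
$x\mapsto\bP^{F_J}_{q,\kappa}(x,1/2)$ is continuous near the origin. By
\eqref{size2}, there are Lebesgue points $x^J$ of $Du_J$, close to the
origin, at which this potential is bounded independently of $J$ and
$|Du_J(x^J)|\ge\lambda_J/2$. The averages of $|Du_J|$ on $B_{1/2}(x^J)$ are
bounded as well. Letting $J\to\infty$ proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} L. Beck \& G. Mingione, \emph{Lipschitz bounds and nonuniform
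ellipticity}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem{BG} L. Boccardo \& T. Gallou\"et, \emph{Non-linear elliptic and
parabolic equations involving measure data}, J. Funct. Anal. \textbf{87}
(1989).

\bibitem{Bo} F. Bouchut, \emph{Hypoelliptic regularity in kinetic equations},
J. Math. Pures Appl. \textbf{81} (2002).

\bibitem{BB} P. Bousquet \& L. Brasco, \emph{$C^1$ regularity of orthotropic
$p$-harmonic functions in the plane}, Anal. PDE \textbf{11} (2018).

\bibitem{BBL} P. Bousquet, L. Brasco \& C. Leone, \emph{Singular orthotropic
functionals with nonstandard growth conditions}, Rev. Mat. Iberoam.
\textbf{40} (2024).

\bibitem{BBLV} P. Bousquet, L. Brasco, C. Leone \& A. Verde, \emph{On the
Lipschitz character of orthotropic $p$-harmonic functions}, Calc. Var. Partial
Differential Equations \textbf{57} (2018).

\bibitem{CM} A. Cianchi \& V. Maz'ya, \emph{Global Lipschitz regularity for a
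class of quasilinear elliptic equations}, Comm. Partial Differential Equations
\textbf{36} (2011).

\bibitem{DKM} P. Daskalopoulos, T. Kuusi \& G. Mingione, \emph{Borderline
estimates for fully nonlinear elliptic equations}, Comm. Partial Differential
Equations \textbf{39} (2014).

\bibitem{D} F. Demengel, \emph{Lipschitz interior regularity for the viscosity
and weak solutions of the pseudo $p$-Laplacian equation}, Adv. Differential
Equations \textbf{21} (2016).

\bibitem{DM} F. Duzaar \& G. Mingione, \emph{Gradient estimates via non-linear
potentials}, Amer. J. Math. \textbf{133} (2011).

\bibitem{Gi} E. Giusti, \emph{Direct methods in the calculus of variations},
World Scientific, 2003.

\bibitem{Gr} L. Grafakos, \emph{Classical Fourier analysis}, third edition,
Springer, 2014.

\bibitem{H} R. He, \emph{Gradient estimates for Hessian equations with measure
data}, arXiv:2610.38846.

\bibitem{KM1} T. Kuusi \& G. Mingione, \emph{Linear potentials in nonlinear
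potential theory}, Arch. Ration. Mech. Anal. \textbf{207} (2013).

\bibitem{KM2} T. Kuusi \& G. Mingione, \emph{A nonlinear Stein theorem},
Calc. Var. Partial Differential Equations \textbf{51} (2014).

\bibitem{LMZ} H. Liu, S. Ma \& S. Zang, \emph{Gradient potential estimates for
$k$-Hessian equations}, arXiv:2611.08184.

\bibitem{M} G. Mingione, \emph{Gradient potential estimates}, J. Eur. Math.
Soc. \textbf{13} (2011).

\bibitem{S} E. M. Stein, \emph{Editor's note: the differentiability of
functions in $\R^n$}, Ann. of Math. \textbf{113} (1981).

\bibitem{T} P. Tolksdorf, \emph{Regularity for a more general class of
quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984).

\bibitem{UU} N. Ural'tseva \& A. Urdaletova, \emph{The boundedness of the
gradients of generalized solutions of degenerate quasilinear nonuniformly
elliptic equations}, Vestnik Leningrad Univ. Math. \textbf{16} (1984).

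\bibitem{Pl} \emph{$C^{1,\alpha}$-regularity of the planar orthotropic
$p$-Laplacian equation}, preprint, arXiv:2612.16748.

\end{thebibliography}

\end{document}
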